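\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\db}{\bar\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sing}{sing}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}

\title[Necessity of pseudoconvexity]
{Local splittings and necessity of pseudoconvexity for subelliptic estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Catlin's characterization of subelliptic estimates by finite type takes
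pseudoconvexity as a hypothesis. We remove this hypothesis for
$(0,1)$-forms: a bounded domain in $\C^n$ with smooth connected boundary
satisfies subelliptic estimates for the $\db$-Neumann problem if and only
if it is pseudoconvex and of finite type. In $\C^3$ we characterize these
estimates at a point of an arbitrary smooth boundary. We also show that
pseudoconvexity is forced by compactness, by local regularity of $\db$,
and by smoothness of the Bergman kernel off the diagonal.

The characterizations come from a local theorem valid in every dimension
and degree: along a connected piece of the boundary with a compactness
estimate in degree $q$, the Levi signature cannot cross the level $q$.
The main tool is a {\em local splitting} of the Dolbeault complex into two
parts, each of which has its own Fredholm index.
\end{abstract}

\maketitle

\section{Introduction}

Subelliptic estimates are the main source of local boundary regularity for
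the Cauchy-Riemann equations \cite{KN65}, and a basic problem is to read
from the geometry of the boundary when they hold. For {\em pseudoconvex}
domains the answer is finite type in the sense of D'Angelo \cite{D82}.
Kohn's multipliers \cite{K79}, together with \cite{DF78}, give the
estimates for real-analytic boundaries, and the full equivalence is due to
Catlin \cite{C83,C87}. The multiplier method has since been made effective
for special domains by Siu \cite{S10}, Catlin-D'Angelo \cite{CD10} and
Kim-Zaitsev \cite{KZ21}. We refer to \cite{DK99} for a survey.

Far less is known once {\em pseudoconvexity is not assumed}. H\"ormander
\cite{H65} characterized the estimates of order $1/2$ on $(0,q)$-forms by
the condition $Z(q)$. Derridj showed that no subelliptic estimate holds at
a point where the Levi form is nondegenerate with exactly $q$ negative
eigenvalues, see Ho \cite{Ho85}. Sufficient conditions, and necessary
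conditions for particular classes of domains, were given by Ho
\cite{Ho85} and Khanh-Zampieri \cite{KhZ11}. Harrington-Raich \cite{HR15}
gave a sufficient condition for closed range.

In $\C^2$, Derridj's result already shows that subellipticity implies
pseudoconvexity. In higher dimension it does not, because $(0,1)$-forms
satisfy the best possible estimate wherever there are two negative
eigenvalues. In fact, a real-analytic boundary of finite type can pass
from strongly pseudoconvex points to such points without ever having
exactly one negative eigenvalue (Section~\ref{examples}). Spectral
characterizations of pseudoconvexity such as Fu's \cite{Fu05} use forms of
all intermediate degrees. Here we show that degree one is enough.

\subsection{Main results}
Throughout, $\Om\subset\C^n$, $n\ge2$, is a bounded domain with $C^\infty$
boundary $b\Om$. We write $e_+(p)$ and $e_-(p)$ for the numbers of positive
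and negative eigenvalues of the Levi form on the $(n-1)$-dimensional space
$T^{1,0}_pb\Om$. Thus pseudoconvexity means $e_-\equiv0$. We denote Sobolev
norms by $\|\cdot\|_s$ and put
$$
Q(u)=\|\db u\|^2+\|\db^*u\|^2+\|u\|^2 .
$$

\begin{Def}
A {\em subelliptic estimate in degree $q$} holds at $p\in b\Om$ if there
are a neighborhood $V$ of $p$ and constants $\eps,C>0$ such that
$\|u\|_\eps^2\le CQ(u)$ for all $(0,q)$-forms $u\in\Dom\db^*$ that are
smooth on $\Ob$ and supported in $V$. A {\em compactness estimate} holds at
$p$ if, for some $V$ and every $\eta>0$, the same forms satisfy
$$
\|u\|^2\le\eta\,Q(u)+C_\eta\|u\|_{-1}^2 .
$$
\end{Def}

A subelliptic estimate implies a compactness estimate. Our first result
characterizes subellipticity with no assumption on the Levi form.

\begin{Thm}\label{global}
Let $b\Om$ be connected. A subelliptic estimate in degree one holds at
every boundary point if and only if $\Om$ is pseudoconvex and of finite
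D'Angelo type. Moreover, $\Om$ is pseudoconvex as soon as a compactness
estimate in degree one holds at every boundary point.
\end{Thm}

In dimension three there is a complete local answer.

\begin{Thm}\label{three}
Let $n=3$ and $p\in b\Om$. A subelliptic estimate in degree one holds at
$p$ if and only if $p$ is of finite D'Angelo type and one of the two sides
of $b\Om$ is pseudoconvex near $p$.
\end{Thm}

Both theorems follow from Catlin's theorem and the next result, which is
the main theorem of the paper.

\begin{Thm}\label{main}
Let $1\le q\le n-1$, and let $M$ be a connected open subset of $b\Om$.
Assume that a compactness estimate in degree $q$ holds at every point of
$M$. Then
\begin{equation}\label{alt}
e_-\le q-1 \ \text{ on all of } M,
\qquad\text{or}\qquad
e_+\le n-q-2 \ \text{ on all of } M .
\end{equation}
\end{Thm}

\begin{Rem}
The sufficient conditions of \cite{KhZ11} and \cite{HR15} come in a convex
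and a concave version, which imply the first and the second alternative in
\eqref{alt} respectively. Theorem~\ref{main} shows that this division is
unavoidable for subellipticity.

Equivalently, the common zero set of all subelliptic multipliers in degree
$q$ meets every path in $b\Om$ from a point with $e_-\ge q$ to a point with
$e_+\ge n-q-1$. The constant path gives Derridj's theorem. We do not claim
a characterization for $q\ge2$, nor in the second alternative for $n\ge4$.
In those cases we prove only the necessity of \eqref{alt}.
\end{Rem}

\subsection{Local regularity and other applications}
In higher degrees we obtain the following.

\begin{Cor}\label{qcomplete}
Let $b\Om$ be connected and $1\le q\le n-1$. If a compactness estimate in
degree $q$ holds at every boundary point, then $e_-\le q-1$ everywhere.
Consequently $H^j(\Om,\mathcal F)=0$ for every $j\ge q$ and every coherent
analytic sheaf $\mathcal F$ on $\Om$.
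\end{Cor}

The regularity properties that one derives from subelliptic estimates also
force pseudoconvexity. For a function or form $f$, let $\sing f\subset\Ob$
be the closed set of points near which $f$ is not smooth up to the
boundary. Following \cite{K79}, we call $\db$ {\em locally regular} if for
every $f\in L^2(\Om)$ with $\db f\in L^2$ there is $u\in L^2(\Om)$ with
$$
\db u=\db f,\qquad \sing u\subset\sing\db f .
$$
Here $u$ need not be the canonical solution. Let $P_k$ be the orthogonal
projection onto the $\db$-closed forms in $L^2_{(0,k)}(\Om)$, so that $P_0$
is the Bergman projection. We call $P_k$ {\em pseudolocal} if
$\sing P_kf$ is contained in the support of $f$ for all $f$.

\begin{Thm}\label{regular}
Let $b\Om$ be connected.
\begin{enumerate}
\item If $P_k$ is pseudolocal for some $0\le k\le n-2$, then $e_-\le k$
everywhere. In particular, if the Bergman kernel is smooth on
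$\Ob\times\Ob$ off the boundary diagonal, then $\Om$ is pseudoconvex.
\item If $\db$ is locally regular, then $\Om$ is pseudoconvex.
\end{enumerate}
\end{Thm}

The first part is a converse to Kerzman's theorem \cite{Ke72}. For
real-analytic boundaries all these properties become equivalent.

\begin{Cor}\label{analytic}
If $b\Om$ is connected and real-analytic, the following are equivalent:
\begin{enumerate}
\item $\Om$ is pseudoconvex;
\item a subelliptic estimate in degree one holds at every boundary point;
\item a compactness estimate in degree one holds at every boundary point;
\item $\db$ is locally regular;
\item the Bergman kernel is smooth on $\Ob\times\Ob$ off the boundary
diagonal.
\end{enumerate}
\end{Cor}

Theorem~\ref{global} also has a counterpart for the Kohn Laplacian.

\begin{Cor}\label{boxb}
Let $n\ge3$ and let $b\Om$ be connected. An estimate
\begin{equation}\label{best}
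\|f\|^2_\eps\le C\big(\|\db_bf\|^2+\|\db_b^*f\|^2+\|f\|^2\big)
\end{equation}
holds for some $\eps>0$ and all smooth $(0,1)$-forms $f$ on $b\Om$ if and
only if $\Om$ is pseudoconvex and of finite type.
\end{Cor}

\subsection{Local splittings and their indices}
We now describe the main tool. Put
$$
H_j=L^2_{(0,j)}(\Om),\qquad H=\bigoplus_{j=0}^nH_j,\qquad D=\db+\db^* ,
$$
and let $\gamma$ act on $H_j$ as $(-1)^j$. We always give
$\Dom D=\Dom\db\cap\Dom\db^*$ the graph norm $Q^{1/2}$. We use the
compactness multipliers of \c{C}elik-Straube \cite{CS09}, but attach them
to subspaces of $H$ rather than to single degrees.

\begin{Def}
Let $E\subset H$ be a closed subspace. A function $\chi\in C^\infty(\Ob)$
is a {\em compactness multiplier of $E$} if $u\mapsto\chi u$ is a compact
map from $E\cap\Dom D$ to $H$. We denote by $C(E)\subset\Ob$ the set of
points where some compactness multiplier of $E$ is nonzero.
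\end{Def}

\begin{Def}
A {\em local splitting} over an open set $U\subset\C^n$ is an orthogonal
decomposition $H=H^-\oplus H^+$ whose projections commute with $\gamma$
and $D$, and have compact commutators with every $\varphi\in C_c^\infty(U)$.
\end{Def}

\begin{Thm}\label{separation}
Let $H=H^-\oplus H^+$ be a local splitting over $U$, and let
$M=U\cap b\Om$ be connected. Then at least one of the sets $C(H^-)$ and
$C(H^+)$ is disjoint from $M$.
\end{Thm}

A compactness estimate in degree $q$ yields a local splitting, obtained by
cutting the Dolbeault complex in that degree. The lower part is compact
where the Levi form has many negative eigenvalues, and the upper part is
compact where it has many positive ones. This is how
Theorem~\ref{separation} implies Theorem~\ref{main}.

To prove Theorem~\ref{separation}, we perturb $D$ by a potential that is
nonconstant only near one boundary point. The perturbed operator has index
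$\pm1$, and this index is the sum of the indices of the two parts. Neither
summand changes when the potential slides along $M$. But each summand
vanishes when the potential sits where the corresponding part is compact.

The idea that the Dolbeault complex leaves a nonzero index on the boundary
comes from Boutet de Monvel \cite{BdM79} and Baum-Douglas-Taylor
\cite{BDT89}. The localization by a large potential is Witten's
\cite{W82}. What we add is the splitting, which needs information in only
one degree and only on $M$. Section~\ref{examples} closes the paper with
examples.

\section{Preliminaries}

\subsection{The operator $D$}
We normalize the Euclidean metric by $|d\bar z_j|=1$, and take $\db$ with
its maximal domain. The operator $D$ is self-adjoint, anticommutes with
$\gamma$, and satisfies
$$
\|Du\|^2=\sum_j\big(\|\db u_j\|^2+\|\db^*u_j\|^2\big),
\qquad u=\sum_j u_j,\quad u_j\in H_j .
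$$
Multiplication by $\varphi\in C^\infty(\Ob)$ preserves $\Dom D$. The
commutator $[D,\varphi]$ is multiplication by a matrix that depends
linearly on $d\varphi$. Forms in $\Dom\db^*$ that are smooth on $\Ob$ are
dense in $\Dom D$, see \cite[Proposition~2.1.1]{H65}. None of these facts
uses pseudoconvexity.

\subsection{The theorems of H\"ormander and Catlin}
For $0\le j\le n$, condition $Z(j)$ holds at $p\in b\Om$ if
$$
e_+(p)\ge n-j\qquad\text{or}\qquad e_-(p)\ge j+1 .
$$

\begin{Thm}[{\cite[\S3.2]{H65}, \cite[\S\S2.4, 3.2]{FK72}}]\label{horm}
If $Z(j)$ holds at $p$, then a subelliptic estimate of order $1/2$ in
degree $j$ holds at $p$.
\end{Thm}

\begin{Thm}[\cite{C83,C87}]\label{catlin}
Let $b\Om$ be pseudoconvex near $p$. A subelliptic estimate in degree one
holds at $p$ if and only if $p$ is of finite D'Angelo type. In that case
subelliptic estimates hold at $p$ in all positive degrees.
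\end{Thm}

\subsection{Compactness multipliers}

\begin{Lem}\label{mult}
Let $E\subset H$ be a closed subspace.
\begin{enumerate}
\item The set $C(E)$ is open in $\Ob$ and contains $\Om$. Every smooth
function supported in $C(E)$ is a compactness multiplier of $E$.
\item If $E\subset\bigoplus_{j\in I}H_j$, then
$C(E)\supset\bigcap_{j\in I}C(H_j)$.
\item If a compactness estimate in degree $j$ holds at $p$, and in
particular if $Z(j)$ holds at $p$, then $p\in C(H_j)$.
\end{enumerate}
\end{Lem}

\begin{proof}
If $\chi_1,\ldots,\chi_m$ are compactness multipliers of $E$ and
$|\chi|\le C\sum|\chi_i|$, then $\chi$ is one as well. Together with
interior ellipticity and Rellich's lemma this gives (1). For (2), take a
product of multipliers of the spaces $H_j$.

For (3), let $\chi$ be supported in the neighborhood $V$ of the estimate.
By density, the estimate applies to $\chi u$ for all
$u\in H_j\cap\Dom D$. If $u_\nu\to0$ weakly in $\Dom D$, then
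$\|\chi u_\nu\|_{-1}\to0$. Hence $\limsup\|\chi u_\nu\|^2\le C\eta$ for
every $\eta>0$, with $C$ independent of $\eta$.
\end{proof}

\section{Splittings of the Dolbeault complex}

For $0\le k\le n-1$ put
\begin{equation}\label{cut}
H^-_k=\bigoplus_{j<k}H_j\oplus P_kH_k,
\qquad
H^+_k=(1-P_k)H_k\oplus\bigoplus_{j>k}H_j .
\end{equation}

\begin{Lem}\label{split}
If $[P_k,\varphi]$ is compact for all $\varphi\in C_c^\infty(U)$, then
$H=H_k^-\oplus H_k^+$ is a local splitting over $U$.
\end{Lem}

\begin{proof}
The projections commute with $\gamma$. Their commutators with $\varphi$ are
$\pm[P_k,\varphi]$ in degree $k$ and zero in the other degrees.

Let $u\in H_k\cap\Dom D$. The form $(1-P_k)u$ lies in $\Dom\db$. It is
orthogonal to $\ran\db$, so it also lies in $\ker\db^*$. Hence the
projections preserve $\Dom D$. Since $\ran\db\subset\ker\db$ and
$\ran\db^*\perp\ker\db$, the operator $D$ maps $H_k^\pm\cap\Dom D$ into
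$H_k^\pm$.
\end{proof}

The next lemma is a local form of a well-known observation, cf.\
\cite{CD97}. It does not require $\db$ to have closed range.

\begin{Lem}\label{comm}
If $U\cap\Ob\subset C(H_k)$, then $[P_k,\varphi]$ is compact for all
$\varphi\in C_c^\infty(U)$.
\end{Lem}

\begin{proof}
Let $u_\nu\in P_kH_k$ tend to $0$ weakly, and put
$v_\nu=(1-P_k)\varphi u_\nu$. Then
$$
\db v_\nu=\db\varphi\wedge u_\nu,\qquad \db^*v_\nu=0,
$$
so $v_\nu\to0$ weakly in $\Dom D$. By Lemma~\ref{mult},
$\bar\varphi v_\nu\to0$ in norm. Therefore
$$
\|v_\nu\|^2=(v_\nu,\varphi u_\nu)=(\bar\varphi v_\nu,u_\nu)\to0 .
$$
Thus $(1-P_k)\varphi P_k$ is compact. Replacing $\varphi$ by $\bar\varphi$
and taking adjoints, we see that $P_k\varphi(1-P_k)$ is compact too. The
commutator is the difference of these two operators.
\end{proof}

\section{The index of a local splitting}

In this section we fix a local splitting $H=H^-\oplus H^+$ over $U$ and
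prove Theorem~\ref{separation}.

\subsection{Perturbation by a potential}
Let $W$ be the exterior algebra of an auxiliary copy of $\C^n$ with
orthonormal basis $\theta_1,\ldots,\theta_n$, and let $\gamma_W$ be its
parity operator. On $H\otimes W$ consider
$$
\Gamma=\gamma\otimes\gamma_W,\qquad
a_j=(d\bar z_j\wedge)\otimes1,\qquad
b_j=\gamma\otimes(\theta_j\wedge).
$$
The operators $a_j,b_j,a_j^*,b_j^*$ anticommute with each other and with
$\Gamma$, except that $a_ja_j^*+a_j^*a_j=b_jb_j^*+b_j^*b_j=1$. We keep
writing $D$ for $D\otimes1$, which acts as
$\sum_j(a_j\partial_{\bar z_j}-a_j^*\partial_{z_j})$.

Call a smooth map $s\colon\C^n\to\C^n$ {\em admissible} if it equals a
nonzero constant $s_\infty$ outside a compact subset of $U$. For such $s$
and $\mu>0$ put
$$
K_s=\sum_j(s_jb_j+\bar s_jb_j^*),\qquad D_{s,\mu}=D+\mu K_s .
$$
Then $K_s$ is bounded and self-adjoint, and $K_s^2=|s|^2$. Since $D$
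anticommutes with $b_j$ and $b_j^*$, the operator $R_s=DK_s+K_sD$ is
multiplication by a matrix that depends linearly on $ds$. Hence
\begin{equation}\label{square}
\|D_{s,\mu}u\|^2=\|Du\|^2+\mu^2\big\||s|u\big\|^2+\mu(R_su,u),
\qquad u\in\Dom D .
\end{equation}

Let $E$ be one of $H^-$, $H^+$, $H$, and let $\Pi$ be the projection onto
$E\otimes W$. Define
$$
D^E_{s,\mu}=D+\mu\,\Pi K_s\qquad\text{on }(E\otimes W)\cap\Dom D .
$$
This operator is self-adjoint in $E\otimes W$ and anticommutes with
$\Gamma$. When it is Fredholm, its {\em index} is the Fredholm index of
its part that maps $\{\Gamma=1\}$ to $\{\Gamma=-1\}$. This equals the trace
of $\Gamma$ on the kernel. By the definition of a local splitting,
\begin{equation}\label{cpt}
[\Pi,K_s]\ \text{ is compact.}
\end{equation}

\begin{Lem}\label{fredholm}
Let $s_t$, $0\le t\le1$, be a smooth family of admissible maps whose zeros
in $\Ob$ all lie in $C(E)$. Then there is $\mu_0$ such that the operators
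$D^E_{s_t,\mu}$ are Fredholm for $\mu\ge\mu_0$, with index independent of
$t$ and $\mu$.
\end{Lem}

\begin{proof}
The union of the zero sets is a compact subset of $C(E)$. Hence there are
a compactness multiplier $\chi$ of $E$ and $c>0$ such that
$|s_t|^2+|\chi|^2\ge c$ on $\Ob$ for all $t$. By \eqref{square},
\begin{equation}\label{coercive}
\|Du\|^2+(c\mu^2-C\mu)\|u\|^2\le\|D_{s_t,\mu}u\|^2+\mu^2\|\chi u\|^2 ,
\end{equation}
where $C$ does not depend on $t$. Let $\mu>C/c$.

Suppose that $u_\nu\in E\otimes W$ tends to $0$ weakly in $\Dom D$ and
that $D^E_{s_t,\mu}u_\nu\to0$. Then $\chi u_\nu\to0$, and \eqref{cpt} gives
$D_{s_t,\mu}u_\nu\to0$. By \eqref{coercive}, $u_\nu\to0$ in the graph norm.
It follows that $D^E_{s_t,\mu}$ has finite-dimensional kernel and closed
range. Being self-adjoint, it is Fredholm. As a bounded map from its fixed
domain to $E\otimes W$, it depends continuously on $(t,\mu)$ in norm, so
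the index is constant.
\end{proof}

If the zeros of $s$ in $\Ob$ lie in $C(E)$, we write $\ind(E,s)$ for the
index of $D^E_{s,\mu}$ with $\mu$ large.

\begin{Lem}\label{rules}
Let $s$ be admissible.
\begin{enumerate}
\item If $s$ has no zeros on $b\Om$, then
$\ind(H,s)=\ind(H^-,s)+\ind(H^+,s)$.
\item If $s=s_\infty$ on $\Ob\setminus C(E)$, then $\ind(E,s)=0$.
\end{enumerate}
\end{Lem}

\begin{proof}
In (1), all three indices are defined by Lemma~\ref{mult}(1). By
\eqref{cpt}, $D_{s,\mu}$ differs from
$D^{H^-}_{s,\mu}\oplus D^{H^+}_{s,\mu}$ by a compact operator.

In (2), Lemma~\ref{fredholm} applies to the family $(1-t)s+ts_\infty$. For
the constant map, $K_s$ commutes with $\Pi$ and $R_s=0$. The kernel is then
trivial by \eqref{square}.
\end{proof}

\subsection{A potential of index $\pm1$}

\begin{Lem}\label{bott}
Let $V\subset U$ be a neighborhood of a point $p\in b\Om$. There is an
admissible map $s$, equal to $s_\infty$ outside $V$, with exactly one zero
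$a$ in $\Ob$, such that $a\in\Om$ and $s(z)=z-a$ near $a$.
\end{Lem}

\begin{proof}
Take real affine coordinates $x=(x',x_{2n})$ centered at $p$, with the
$x_{2n}$-axis along the outer normal. Choose smooth functions $\alpha$ and
$\beta$ on $\R$ such that
\begin{itemize}
\item $\alpha(t)=1$ and $\beta(t)=t-1$ for $t\le2$;
\item $\beta(t)>0$ for $t\ge2$;
\item $\alpha(t)=0$ and $\beta(t)=2$ for $t\ge3$.
\end{itemize}
The map $x\mapsto(\alpha(|x|^2)x',\beta(|x|^2))$ is a nonzero constant
outside a ball. Its only zeros are $(0,\pm1)$, and they are nondegenerate.

Replace $x$ by $x/\delta$ with $\delta$ small. The new map is constant
outside a compact subset of $V$, and its zeros are $a=(0,-\delta)\in\Om$
and $(0,\delta)\notin\Ob$. Composing with an invertible real linear map
$\R^{2n}\to\C^n$, we obtain $s(z)=z-a+O(|z-a|^2)$. A cutoff in a small ball
around $a$ removes the error term and creates no new zeros.
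\end{proof}

\begin{Pro}\label{one}
For $s$ as in Lemma~\ref{bott}, $\ind(H,s)=\pm1$.
\end{Pro}

\begin{proof}
We may assume $a=0$. Consider first the model operator
$$
D_0=D+\mu\sum_j(z_jb_j+\bar z_jb_j^*)
$$
on all of $\C^n$. The anticommutation relations give
$$
D_0^2=-\tfrac14\Delta+\mu^2|z|^2+\mu R,
\qquad R=\sum_j(a_jb_j^*+b_ja_j^*) .
$$
The scalar oscillator $-\frac14\Delta+\mu^2|z|^2$ has eigenvalues
$\mu(n+m)$, $m=0,1,\ldots$. The lowest one is simple, with eigenfunction
$e^{-\mu|z|^2}$.

The fiber is the exterior algebra on the $2n$ generators
$d\bar z_j,\theta_j$, and $R$ is the derivation that exchanges $d\bar z_j$
and $\theta_j$. So the eigenvalues of $R$ are integers $\ge-n$. The
eigenvalue $-n$ is simple, with eigenvector
$\bigwedge_j(d\bar z_j-\theta_j)$. Hence $\ker D_0$ is spanned by one
Gaussian $g$ of norm one, and
\begin{equation}\label{gap}
\|D_0f\|^2\ge\mu\big(\|f\|^2-|(f,g)|^2\big)
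\end{equation}
for all compactly supported $f\in W^1$.

Choose real smooth functions with $\chi_0^2+\chi_1^2=1$, where $\chi_0=1$
near $0$ and $\chi_0$ is supported in a ball in $\Om$ on which $s(z)=z$.
Since $\chi_0\,d\chi_0+\chi_1\,d\chi_1=0$, we have
$$
\sum_{i=0,1}\|D_{s,\mu}(\chi_iu)\|^2
=\|D_{s,\mu}u\|^2+\sum_{i=0,1}\|[D,\chi_i]u\|^2
\le\|D_{s,\mu}u\|^2+C\|u\|^2 ,
$$
with $C$ independent of $\mu$. On the support of $\chi_1$ in $\Ob$, $|s|$
is bounded below. So \eqref{square} gives
$\|D_{s,\mu}(\chi_1u)\|^2\ge\mu\|\chi_1u\|^2$ for large $\mu$. Applying
\eqref{gap} to $f=\chi_0u$, we conclude that
$$
\|D_{s,\mu}u\|^2\ge(\mu-C)\|u\|^2\qquad\text{whenever } u\perp\chi_0g .
$$
On the other hand, $D_{s,\mu}(\chi_0g)=[D,\chi_0]g$ stays bounded and
$\|\chi_0g\|\to1$ as $\mu\to\infty$.

Therefore, for large $\mu$, the spectral subspace of $D_{s,\mu}$ for the
interval $[-\sqrt{\mu/2},\sqrt{\mu/2}]$ has dimension exactly one. Nonzero
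eigenvalues occur in pairs $\pm\lambda$, because $\Gamma$ anticommutes with
$D_{s,\mu}$. So this subspace is the kernel, and the trace of $\Gamma$ on
it is $\pm1$.
\end{proof}

\subsection{Proof of Theorem~\ref{separation}}
Suppose that there are points $p_+\in M\cap C(H^+)$ and
$p_-\in M\cap C(H^-)$. Since $M$ is connected, there is a smooth vector
field, compactly supported in $U$ and tangent to $b\Om$, whose flow
$\Phi_t$ satisfies $\Phi_1(p_+)=p_-$. Indeed, if $p_+\ne p_-$, it suffices
to extend the velocity field of an embedded arc in $M$ from $p_+$ to $p_-$.
The flow preserves $U$, $b\Om$ and $\Om$.

Choose a neighborhood $V\subset U$ of $p_+$ so small that
$$
V\cap\Ob\subset C(H^+),\qquad \Phi_1(V)\cap\Ob\subset C(H^-).
$$
Take $s$ from Lemma~\ref{bott} and put $s_t=s\circ\Phi_t^{-1}$. Each $s_t$
is admissible, and its only zero in $\Ob$ is the interior point
$\Phi_t(a)$. Lemma~\ref{fredholm} gives $\ind(H^-,s_0)=\ind(H^-,s_1)$.
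Lemma~\ref{rules}(2) gives
$$
\ind(H^+,s_0)=0,\qquad \ind(H^-,s_1)=0 .
$$
Hence $\ind(H,s_0)=0$ by Lemma~\ref{rules}(1). This contradicts
Proposition~\ref{one}. \qed

\section{Restrictions on the Levi signature}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose an open set $U\subset\C^n$ with $U\cap b\Om=M$. By
Lemma~\ref{mult}, $U\cap\Ob\subset C(H_q)$. By Lemmas~\ref{comm} and
\ref{split}, $H=H_q^-\oplus H_q^+$ is a local splitting over $U$.

If both alternatives in \eqref{alt} fail, there are points $p_\pm\in M$
with
$$
e_-(p_-)\ge q,\qquad e_+(p_+)\ge n-q-1 .
$$
Then $Z(j)$ holds at $p_-$ for $0\le j\le q-1$, and at $p_+$ for
$q+1\le j\le n$. In degree $q$ we have a compactness estimate at both
points by assumption. Now $H_q^-$ involves only degrees $\le q$, and
$H_q^+$ only degrees $\ge q$. So Lemma~\ref{mult} gives
$p_-\in C(H_q^-)$ and $p_+\in C(H_q^+)$, contrary to
Theorem~\ref{separation}.
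\end{proof}

\begin{proof}[Proof of Corollary~\ref{qcomplete} and Theorem~\ref{global}]
At a boundary point farthest from the origin, $e_+=n-1$. So the second
alternative in \eqref{alt} is impossible for $M=b\Om$, and $e_-\le q-1$
everywhere. By Eastwood-Vigna Suria \cite{EV80}, a domain in $\C^n$ with
$C^2$ boundary and $e_-\le q-1$ has no coherent cohomology in degrees
$\ge q$. This proves Corollary~\ref{qcomplete}.

For $q=1$ we obtain pseudoconvexity, and Theorem~\ref{global} follows from
Theorem~\ref{catlin}.
\end{proof}

\section{Reflection in the boundary}

To treat the concave alternative in $\C^3$ we compare the two sides of the
boundary. For pseudoconvex hypersurfaces, comparisons of this kind are
known from the microlocal methods of Kohn \cite{K02} and Khanh
\cite{Kh16}. We give a direct argument.

Let $r$ be the signed distance to $b\Om$, negative in $\Om$, and let
$\nu=\nabla r$. Near $p\in b\Om$, choose an orthonormal frame
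$\omega_1,\ldots,\omega_n$ of $(1,0)$-forms with $\omega_n=2\partial r$.
In the dual frame, $L_1,\ldots,L_{n-1}$ are tangent to the level sets of
$r$, and $L_n=\frac12(\nu-iJ\nu)$, where $J$ is the complex structure.

Write a form as $u=u'+\bar\omega_n\wedge u''$, where $u'$ and $u''$ do not
contain $\bar\omega_n$. A smooth $u$ lies in $\Dom\db^*$ exactly when
$u''=0$ on $b\Om$. Let $\iota_j$ be the adjoint of $\bar\omega_j\wedge$,
and put
$$
\db_\tau=\sum_{j<n}\bar\omega_j\wedge\bar L_j,\qquad
\vartheta_\tau=-\sum_{j<n}\iota_jL_j ,
$$
where the vector fields act on the coefficients in this frame.

\begin{Lem}\label{tang}
For smooth $u\in\Dom\db^*$ supported near $p$, we have
$\|r\nabla u\|^2\lesssim Q(u)$ and
$$
Q(u)\approx\|\db_\tau u'\|^2+\|\vartheta_\tau u'\|^2+\|\bar L_nu'\|^2
+\|u'\|^2+\|u''\|_1^2 .
$$
\end{Lem}

\begin{proof}
Let $\|\cdot\|_{-1}$ be the norm dual to $W^1_0(\Om)$. Since
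$D^2=-\frac14\Delta$ as differential operators, we have
$\|\Delta u\|_{-1}^2\lesssim Q(u)$. If $A$ is a smooth matrix function and
$Au=0$ on $b\Om$, the estimate for the Dirichlet problem gives
$$
\|Au\|_1\lesssim\|\Delta(Au)\|_{-1}\lesssim\|\Delta u\|_{-1}+\|u\| .
$$
Taking $Au=ru$ and $Au=u''$, we bound $\|r\nabla u\|^2$ and $\|u''\|_1^2$
by a multiple of $Q(u)$. Finally, up to terms of size
$O(|\nabla u''|+|u|)$,
$$
\db u=\db_\tau u'+\bar\omega_n\wedge\bar L_nu',\qquad
\db^*u=\vartheta_\tau u' ,
$$
and the two terms in the first formula are orthogonal.
\end{proof}

\begin{Pro}\label{reflect}
Let $\Om'$ be a smoothly bounded domain that coincides with
$\C^n\setminus\Ob$ near $p$. Let $1\le q\le n-2$ and $0<\eps\le1$. A
subelliptic estimate of order $\eps$ holds at $p$ in degree $q$ on $\Om$ if
and only if it holds at $p$ in degree $n-1-q$ on $\Om'$.
\end{Pro}

\begin{proof}
By symmetry it suffices to prove one implication. Assume the estimate on
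$\Om$. Lemma~\ref{tang} applies on both sides with the same frame. Let
$\sigma$ be the reflection $y+t\nu(y)\mapsto y-t\nu(y)$, $y\in b\Om$. Along
$b\Om$ we have
\begin{equation}\label{push}
\sigma_*L_j=L_j\quad(j<n),\qquad \sigma_*L_n=-\bar L_n .
\end{equation}
Hence these identities hold nearby up to vector fields with coefficients
$O(|r|)$.

Let $u$ be a smooth form of degree $n-1-q$ on $\overline{\Om'}$, supported
near $p$ and in the domain of $\db^*$. Write $u'=\sum u_I\bar\omega_I$ and
put
$$
v=\sum_I\overline{u_I\circ\sigma}\;{*\bar\omega_I},
$$
where $*$ is the algebraic Hodge star on the exterior algebra generated by
$\bar\omega_1,\ldots,\bar\omega_{n-1}$. Then $v$ is a form of degree $q$ on
$\Ob$ with $v''=0$.

The star exchanges $\bar\omega_j\wedge$ and $\iota_j$, up to a sign that
depends only on the degree. By \eqref{push},
$$
|\db_\tau v|+|\vartheta_\tau v|+|\bar L_nv|
\lesssim\big(|\vartheta_\tau u'|+|\db_\tau u'|+|\bar L_nu'|
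+|r\nabla u|+|u|\big)\circ\sigma .
$$
Lemma~\ref{tang} now gives $Q_\Om(v)\lesssim Q_{\Om'}(u)$, and therefore
$$
\|u\|_\eps^2\lesssim\|v\|_\eps^2+\|u''\|_1^2\lesssim Q_{\Om'}(u).
\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{three}]
If the estimate holds at $p$, it holds on a connected neighborhood $M$ of
$p$ in $b\Om$. For $n=3$ and $q=1$, Theorem~\ref{main} gives $e_-\equiv0$
or $e_+\equiv0$ on $M$. So one of the two sides is pseudoconvex near $p$.

Conversely, assume that one side is pseudoconvex near $p$. By
Proposition~\ref{reflect}, the estimates in degree one on the two sides are
equivalent. By Theorem~\ref{catlin}, they hold exactly when $p$ is of
finite type.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{boxb}]
Assume \eqref{best}, with $\eps\le1$. Let $u$ be a $(0,1)$-form as in
Lemma~\ref{tang}. For $t\le0$, let $f_t$ be the form on $b\Om$ whose
coefficients at $y$ are those of $u'$ at $y+t\nu(y)$.

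In the coordinates $(y,t)$, each $L_j$ with $j<n$ differs from its value at
$t=0$ by a vector field with coefficients $O(|t|)$. On $b\Om$, the
operators $\db_b,\db_b^*$ agree with $\db_\tau,\vartheta_\tau$ up to terms
of order zero. We apply \eqref{best} to $f_t$, integrate in $t$, and use
Lemma~\ref{tang} to obtain
$$
\int\|f_t\|_\eps^2\,dt\lesssim Q(u).
$$
Since $\partial_t=2\bar L_n-iJ\nu$ and $J\nu$ is tangential, we also have
$\int\|\partial_tf_t\|_{\eps-1}^2\,dt\lesssim Q(u)$.

Extend $f_t$ evenly in $t$ and take the Fourier transform, with $\xi$ dual
to $y$ and $\tau$ dual to $t$. The inequality
$$
(1+|\xi|^2+\tau^2)^\eps\le(1+|\xi|^2)^\eps+\tau^2(1+|\xi|^2)^{\eps-1}
$$
gives $\|u'\|_\eps^2\lesssim Q(u)$. As $\|u''\|_1^2\lesssim Q(u)$, a
subelliptic estimate in degree one holds on $\Om$ at every boundary point.
Theorem~\ref{global} shows that $\Om$ is pseudoconvex and of finite type.

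The converse is known. On a pseudoconvex domain, subelliptic estimates in
degrees $1$ and $n-2$ imply \eqref{best}, see \cite{Kh16}, and
Theorem~\ref{catlin} provides these estimates.
\end{proof}

\section{Local regularity}

\subsection{Pseudolocal projections}
Without a compactness estimate, the part of $H_k^+$ in degree $k$ needs a
separate argument.

\begin{Lem}\label{far}
If $p\in b\Om$ is farthest from the origin, then $p\in C(H_k^+)$ for
$0\le k\le n-1$.
\end{Lem}

\begin{proof}
The boundary is strongly convex near $p$, and its tangent hyperplane at $p$
meets $\Ob$ only at $p$. Hence the tangent hyperplanes at nearby boundary
points also support $\Om$. It follows that the convex hull $\widehat\Om$ of
$\Om$ coincides with $\Om$ in a neighborhood $V$ of $p$. We may assume that
$Z(j)$ holds on $V\cap b\Om$ for all $j\ge1$. This takes care of the
degrees $j>k$.

In degree $k$, let $u_\nu\in(1-P_k)H_k$ tend to $0$ weakly in $\Dom D$. Take
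a real $\chi\in C_c^\infty(V)$ and regard $f_\nu=\chi^2u_\nu$ as a form on
$\widehat\Om$. Since $\widehat\Om$ is bounded and convex, it has a bounded
$\db$-Neumann operator $N$ in degree $k+1$, see \cite{H65}. Put
$$
w_\nu=N\db f_\nu,\qquad v_\nu=\db^*w_\nu .
$$
Then $\db w_\nu=0$, $\db v_\nu=\db f_\nu$, and $w_\nu\to0$ weakly in the
graph norm on $\widehat\Om$.

The two domains agree in $V$, so Lemma~\ref{mult} shows that $w_\nu\to0$ in
$L^2$ on the support of $\chi$. The forms $\db f_\nu$ are bounded in $L^2$
and vanish outside this support. Hence
$$
\|v_\nu\|^2=(\db f_\nu,w_\nu)\to0 .
$$
The restriction of $f_\nu-v_\nu$ to $\Om$ is $\db$-closed, so it is
orthogonal to $u_\nu$. Therefore
$\|\chi u_\nu\|^2=(f_\nu,u_\nu)_\Om=(v_\nu,u_\nu)_\Om\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{regular}(1)]
Let $\varphi,\psi\in C^\infty(\Ob)$ have disjoint supports. By the closed
graph theorem, $\psi P_k\varphi$ is bounded from $L^2$ to $W^1$, so it is
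compact on $L^2$. The same follows for continuous $\varphi,\psi$ with
disjoint supports, by inserting smooth cutoffs.

Kasparov's lemma \cite[Lemma~5.4.7]{HiR00} states that a bounded operator
with this property has compact commutators with all continuous functions on
$\Ob$. By Lemma~\ref{split}, \eqref{cut} is a local splitting over $\C^n$.

By Lemma~\ref{far}, $C(H_k^+)$ meets $b\Om$. So $C(H_k^-)$ does not, by
Theorem~\ref{separation}. But a point with $e_-\ge k+1$ satisfies $Z(j)$
for all $j\le k$, and would lie in $C(H_k^-)$. Hence $e_-\le k$ everywhere.
\end{proof}

\subsection{Arbitrary solutions}
For the second part we have no linear solution operator, and we use instead
an analyticity argument in the spirit of Gleason \cite{G64}.

\begin{proof}[Proof of Theorem~\ref{regular}(2)]
Let $S=\{p\in b\Om: e_-(p)=0\}$, which is a compact set, and suppose that
$S\ne b\Om$. Since $b\Om$ is connected, so is $\C^n\setminus\Ob$. Hence the
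open set $G=\C^n\setminus S$ is connected.

Let $A$ be the Bergman space of $\Om$. By Levi's extension theorem, every
$h\in A$ extends holomorphically across each point with $e_-\ge1$. Thus
$\sing h\subset S$. For $\lambda\in\C^n$ define
$$
T_\lambda\colon A^n\to A,\qquad T_\lambda g=\sum_j(z_j-\lambda_j)g_j .
$$

{\bf Claim.} For $\lambda\in G$, the range of $T_\lambda$ is closed and has
finite codimension.

Choose open sets $V_1,\ldots,V_n$ that cover $S$, and functions
$\varphi_j\in C_c^\infty(\{z_j\ne\lambda_j\})$ with $\varphi_j=1$ on $V_j$.
Given $h\in A$ and $j$, put $f=\varphi_jh/(z_j-\lambda_j)$. Then
$\db f=h\,\db\varphi_j/(z_j-\lambda_j)$ is in $L^2$. Local regularity gives
$u\in L^2$ with $\db u=\db f$ and $\sing u\subset(\sing h)\setminus V_j$.
Then $f-u\in A$, and the function
$$
h'=h-(z_j-\lambda_j)(f-u)=(1-\varphi_j)h+(z_j-\lambda_j)u
$$
lies in $A$ and satisfies $\sing h'\subset(\sing h)\setminus V_j$.

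Applying this step for $j=1,\ldots,n$ in turn, we reach a remainder that is
smooth on $\Ob$. So the map
$$
A^n\oplus(A\cap W^1(\Om))\to A,\qquad (g,h)\mapsto T_\lambda g+h,
$$
is onto. It differs from $(g,h)\mapsto T_\lambda g$ by a compact operator,
which proves the claim.

Let $Y$ be the set of $\lambda\in G$ for which $T_\lambda$ is not onto. Fix
$\lambda_0\in G$, let $X=\ker T_{\lambda_0}$, and let $F$ be a complement of
$\ran T_{\lambda_0}$. The map
$$
B_\lambda\colon X^\perp\oplus F\to A,\qquad (g,h)\mapsto T_\lambda g+h,
$$
depends holomorphically on $\lambda$ and is invertible near $\lambda_0$.
For such $\lambda$, $T_\lambda$ is onto exactly when the $F$-component of
$B_\lambda^{-1}T_\lambda|_X$ maps $X$ onto $F$. Since $\dim F<\infty$, this
fails exactly on the common zero set of a family of holomorphic
determinants.

By the identity theorem, the interior of $Y$ is therefore closed in $G$. It
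contains $\Om$, because for $\lambda\in\Om$ all functions in
$\ran T_\lambda$ vanish at $\lambda$. Hence $Y=G$. But $T_\lambda$ is onto
when $|\lambda_1|>\sup_\Om|z_1|$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{analytic}]
Condition (1) implies (2) by \cite{K79,DF78}, and (2) implies (3). On a
pseudoconvex domain, (2) implies (4) by \cite{KN65,K79}, and (5) by the
extension of Kerzman's theorem in \cite{Be86,Bo87}. Each of (3), (4) and
(5) implies (1), by Theorems~\ref{global} and \ref{regular}.
\end{proof}

\section{Examples}\label{examples}

\subsection*{A domain of finite type on which the signature jumps}
Let $n\ge4$ and
$$
\Om=\{(z,w)\in\C^{n-1}\times\C:\ (|z|^2-1)^2+|w|^2<1/9\}.
$$
The boundary is real-analytic and diffeomorphic to $S^{2n-3}\times S^2$.
Being compact, it contains no germ of a complex curve \cite{DF78}, so it is
of finite type \cite{D93}. The complex Hessian of the defining function on
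a vector $(a,b)$ is
$$
2(|z|^2-1)|a|^2+2|\langle a,z\rangle|^2+|b|^2 .
$$
On the $(n-2)$-dimensional space $z^\perp\times\{0\}$, which is complex
tangent to $b\Om$, it equals $2(|z|^2-1)|a|^2$. On the orthogonal
complement it is positive definite, since $|z|^2\ge2/3$. Hence
$$
(e_+,e_-)=
\begin{cases}
(n-1,\,0), & |z|>1,\\
(1,\,0), & |z|=1,\\
(1,\,n-2), & |z|<1 .
\end{cases}
$$
Let $1\le q\le n-3$. No point has exactly $q$ negative eigenvalues, so
Derridj's condition gives no information. Estimates of order $1/2$ in
degree $q$ hold at all points with $|z|\ne1$, and the remaining points are
of finite type. Nevertheless, Theorem~\ref{main} shows that even
compactness fails in degree $q$ at every point with $|z|=1$.

\subsection*{Domains with holes}
For $n\ge3$ a spherical shell satisfies $Z(1)$ everywhere, so the boundary
must be connected in Theorem~\ref{global}. In $\C^3$ all cases can be
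listed. Write $\Om=\Om_0\setminus\bigcup_{i\ge1}\overline{\Om_i}$, where the
$\Om_i$ are bounded domains whose boundaries are the components of $b\Om$.
Each $b\Om_i$ has a strongly convex point. By Theorem~\ref{main},
Proposition~\ref{reflect} and Theorem~\ref{catlin}, subelliptic estimates
in degree one hold everywhere on $b\Om$ if and only if $\Om_0$ and all the
holes $\Om_i$ are pseudoconvex and of finite type.

\subsection*{Complements of special domains}
Let $F_1,\ldots,F_N$ be holomorphic germs at $0\in\C^2$ with an isolated
common zero at $0$. Kim-Zaitsev \cite{KZ21} give an order of subellipticity
in degree one, depending only on the multiplicity, for the special domain
$\operatorname{Re}z_3+\sum|F_j|^2<0$. By Proposition~\ref{reflect}, the
same order holds for its complement. More generally, by
Theorem~\ref{three} and Proposition~\ref{reflect}, every question about
orders of subellipticity in degree one in $\C^3$ reduces to the
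pseudoconvex case.

\begin{thebibliography}{BdM79}

\bibitem[BDT89]{BDT89} P.~Baum, R.G.~Douglas and M.E.~Taylor, Cycles and
relative cycles in analytic $K$-homology. {\em J. Differential Geom.} 30
(1989), 761--804.

\bibitem[Be86]{Be86} S.~Bell, Differentiability of the Bergman kernel and
pseudo-local estimates. {\em Math. Z.} 192 (1986), 467--472.

\bibitem[Bo87]{Bo87} H.P.~Boas, Extension of Kerzman's theorem on
differentiability of the Bergman kernel function. {\em Indiana Univ. Math.
J.} 36 (1987), 495--499.

\bibitem[BdM79]{BdM79} L.~Boutet de Monvel, On the index of Toeplitz
operators of several complex variables. {\em Invent. Math.} 50 (1979),
249--272.

\bibitem[C83]{C83} D.W.~Catlin, Necessary conditions for subellipticity of
the $\db$-Neumann problem. {\em Ann. of Math.} 117 (1983), 147--171.

\bibitem[C87]{C87} D.W.~Catlin, Subelliptic estimates for the
$\db$-Neumann problem on pseudoconvex domains. {\em Ann. of Math.} 126
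(1987), 131--191.

\bibitem[CD97]{CD97} D.W.~Catlin and J.P.~D'Angelo, Positivity conditions
for bihomogeneous polynomials. {\em Math. Res. Lett.} 4 (1997), 555--567.

\bibitem[CD10]{CD10} D.W.~Catlin and J.P.~D'Angelo, Subelliptic estimates.
In {\em Complex Analysis}, Trends Math., Birkh\"auser, 2010, 75--94.

\bibitem[CS09]{CS09} M.~\c{C}elik and E.J.~Straube, Observations regarding
compactness in the $\db$-Neumann problem. {\em Complex Var. Elliptic Equ.}
54 (2009), 173--186.

\bibitem[D82]{D82} J.P.~D'Angelo, Real hypersurfaces, orders of contact,
and applications. {\em Ann. of Math.} 115 (1982), 615--637.

\bibitem[D93]{D93} J.P.~D'Angelo, {\em Several Complex Variables and the
Geometry of Real Hypersurfaces}. CRC Press, 1993.

\bibitem[DK99]{DK99} J.P.~D'Angelo and J.J.~Kohn, Subelliptic estimates and
finite type. In {\em Several Complex Variables}, MSRI Publ. 37, 1999,
199--232.

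\bibitem[DF78]{DF78} K.~Diederich and J.E.~Forn\ae ss, Pseudoconvex domains
with real-analytic boundary. {\em Ann. of Math.} 107 (1978), 371--384.

\bibitem[EV80]{EV80} M.G.~Eastwood and G.~Vigna Suria, Cohomologically
complete and pseudoconvex domains. {\em Comment. Math. Helv.} 55 (1980),
413--426.

\bibitem[FK72]{FK72} G.B.~Folland and J.J.~Kohn, {\em The Neumann Problem
for the Cauchy-Riemann Complex}. Ann. of Math. Studies 75, Princeton, 1972.

\bibitem[Fu05]{Fu05} S.~Fu, Hearing pseudoconvexity with the Kohn
Laplacian. {\em Math. Ann.} 331 (2005), 475--485.

\bibitem[G64]{G64} A.M.~Gleason, Finitely generated ideals in Banach
algebras. {\em J. Math. Mech.} 13 (1964), 125--132.

\bibitem[HR15]{HR15} P.S.~Harrington and A.~Raich, Closed range for $\db$
and $\db_b$ on bounded hypersurfaces in Stein manifolds. {\em Ann. Inst.
Fourier} 65 (2015), 1711--1754.

\bibitem[HiR00]{HiR00} N.~Higson and J.~Roe, {\em Analytic $K$-Homology}.
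Oxford University Press, 2000.

\bibitem[Ho85]{Ho85} L.-H.~Ho, Subellipticity of the $\db$-Neumann problem
on nonpseudoconvex domains. {\em Trans. Amer. Math. Soc.} 291 (1985),
43--73.

\bibitem[H65]{H65} L.~H\"ormander, $L^2$ estimates and existence theorems
for the $\db$ operator. {\em Acta Math.} 113 (1965), 89--152.

\bibitem[Ke72]{Ke72} N.~Kerzman, The Bergman kernel function.
Differentiability at the boundary. {\em Math. Ann.} 195 (1972), 149--158.

\bibitem[Kh16]{Kh16} T.V.~Khanh, Equivalence of estimates on a domain and
its boundary. {\em Vietnam J. Math.} 44 (2016), 29--48.

\bibitem[KhZ11]{KhZ11} T.V.~Khanh and G.~Zampieri, Subellipticity of the
$\db$-Neumann problem on a weakly $q$-pseudoconvex/concave domain.
{\em Adv. Math.} 228 (2011), 1938--1965.

\bibitem[KZ21]{KZ21} S.-Y.~Kim and D.~Zaitsev, Triangular resolutions and
effectiveness for holomorphic subelliptic multipliers. {\em Adv. Math.} 387
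(2021), 107803.

\bibitem[K79]{K79} J.J.~Kohn, Subellipticity of the $\db$-Neumann problem
on pseudo-convex domains: sufficient conditions. {\em Acta Math.} 142
(1979), 79--122.

\bibitem[K02]{K02} J.J.~Kohn, Superlogarithmic estimates on pseudoconvex
domains and CR manifolds. {\em Ann. of Math.} 156 (2002), 213--248.

\bibitem[KN65]{KN65} J.J.~Kohn and L.~Nirenberg, Non-coercive boundary
value problems. {\em Comm. Pure Appl. Math.} 18 (1965), 443--492.

\bibitem[S10]{S10} Y.-T.~Siu, Effective termination of Kohn's algorithm for
subelliptic multipliers. {\em Pure Appl. Math. Q.} 6 (2010), 1169--1241.

\bibitem[W82]{W82} E.~Witten, Supersymmetry and Morse theory.
{\em J. Differential Geom.} 17 (1982), 661--692.

\end{thebibliography}

\end{document}
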